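\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Fq}{\mathbb{F}_q}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Representation growth in perfect algebraic groups]{Representation growth of arithmetic subgroups of perfect algebraic groups}
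\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, up to factors bounded independently of the prime, the local representation zeta functions of a connected linear algebraic group over a number field are $p$-adic integrals of the minors of the commutator matrix of its Lie algebra. This answers a question of Avni, Klopsch, Onn and Voll. It yields a formula for the degree of representation growth of arithmetic groups with the congruence subgroup property in perfect algebraic groups, semisimple or not. In particular this degree is rational and is determined by the complex Lie algebra.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent Given a group $\Gamma$, write $R_N(\Gamma)$ for the number of its irreducible complex representations of dimension at most $N$, up to isomorphism. When $\Gamma$ is profinite, only continuous representations are counted. If these numbers are finite, the representation zeta function of $\Gamma$ is
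\[\zeta_\Gamma(s)=\sum_{\rho\ \mathrm{irreducible}}(\dim\rho)^{-s}.\]
When the sum is infinite, its abscissa of convergence $\alpha(\Gamma)$ equals $\limsup_N\log R_N(\Gamma)/\log N$ and is called the degree of representation growth. Relating this number to the structure of $\Gamma$ is one of the basic problems of the subject \cite[Section 3]{Kl}.

Let $G$ be a linear algebraic group over a number field $k$ and let $S$ be a finite set of places containing the archimedean ones. An $S$-arithmetic subgroup $\Gamma$ of $G(k)$ has the congruence subgroup property if the map from $\widehat\Gamma$ to the congruence completion has finite kernel. For such a $\Gamma$, with $G$ semisimple and simply connected, the following is known.
\begin{enumerate}[I.]
\item $\alpha(\Gamma)$ is finite \cite{LM}, and the zeta function of some finite index subgroup is an Euler product \cite{LL}.
\item $\alpha(\Gamma)$ is a rational number \cite{Av}.
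\item If $G$ is absolutely almost simple, then $\alpha(\Gamma)$ depends only on its absolute root system \cite{AKOV2}.
\end{enumerate}
The proofs of II and III approximate the Euler factors by integrals of definable functions which encode a sequence of reductions in Clifford theory. As Avni points out, his proof gives no information on the value of $\alpha(\Gamma)$. Avni, Klopsch, Onn and Voll leave open whether an equally effective approximation can be made with polynomials \cite[Section 1.2]{AKOV2}. Upper bounds for $\alpha(\Gamma)$ have been obtained from the singularities of representation varieties \cite{AA}.

The natural setting for these questions is wider: it consists of the perfect algebraic groups, that is, those with $G=[G,G]$, such as $\SL_n\ltimes\mb{G}_a^n$. When there is a unipotent radical, the results we know of concern one prime at a time or principal congruence subgroups \cite{Ja,AKOV1,PP}. They do not determine $\alpha(\Gamma)$, since a product of principal congruence subgroups over all primes has infinite index. For unipotent groups, where one counts representations up to twisting, see \cite{HMR,DV}.

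In this paper we show that polynomials do suffice, for every connected group, and we use this to extend II and III to perfect groups, with a formula for $\alpha(\Gamma)$. The statements need some notation.

Let $G\leq\GL_n$ be connected and defined over $k$, and let $e_1,\ldots,e_d$ be a basis of its Lie algebra $\g$. Write $[e_i,e_j]=\sum_l c_{ij}^le_l$. The \emph{commutator matrix} of $\g$ is the matrix of linear forms
\[B(x)=\Big(\sum_l c_{ij}^lx_l\Big)_{1\leq i,j\leq d}.\]
Let $F$ be a $p$-adic field containing $k$, with valuation ring $\oo$, residue field $\Fq$ and normalized absolute value. For $x\in F^d$ put
\[w(x)=\max\{|f(x)|: f\text{ is a minor of }B\},\]
where the empty minor $1$ is included. With the Haar measure for which $\oo^d$ has volume one, set
\[Z_F(s)=\int_{F^d}w(x)^{-1-s/2}\,dx\qquad\text{and}\qquad Z_{F,m}(s)=\int_{p^{-m}\oo^d}w(x)^{-1-s/2}\,dx.\]
We call $F$ \emph{admissible} if it is unramified over $\mb{Q}_p$ and $p>n^2[F:\mb{Q}_p]$. Almost all completions of any given finite extension of $k$ are admissible.

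\begin{thm}\label{T1}
Let $G\leq\GL_n$ be a connected algebraic group over $k$ and let $s_0>0$. There are constants $p_0$ and $C$ such that
\[C^{-1}Z_{F,m}(s)\leq\zeta_{G(\oo/p^m\oo)}(s)\leq C\,Z_{F,m}(s)\]
for all admissible $F$ with $p>p_0$, all $m\geq1$ and all $s\in[0,s_0]$. If $G$ is perfect and simply connected, then moreover
\[C^{-1}\big(Z_F(s)-1\big)\leq\zeta_{G(\oo)}(s)-1\leq C\big(Z_F(s)-1\big),\]
where the value $+\infty$ is allowed.
\end{thm}

Suppose now that $\g$ is perfect and non-zero. Let $E$ be a prime divisor on a normal variety with function field $k(x_1,\ldots,x_d)$. Let $a(E)\geq0$ be the largest order of pole along $E$ of a minor of $B$, and let $b(E)=-\operatorname{ord}_E(dx_1\wedge\dots\wedge dx_d)$. We define
\[\kappa(\g)=\sup_{a(E)>0}\frac{b(E)}{a(E)}\qquad\text{and}\qquad\alpha(\g)=2\kappa(\g)-2.\]
The supremum is attained on a log resolution of an explicit ideal (Lemma \ref{kappa}). For $\mf{sl}_2$ and $\mf{sl}_3$ the hyperplane at infinity gives the ratios $4/2$ and $9/6$, which correspond to the known degrees $2$ and $1$ \cite{LL,AKOV1}. We shall say that a group $\Gamma$ has \emph{strict degree} $\alpha$ if, for some constant $C$,
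\[\frac{N^\alpha}{\log N}\ll R_N(\Gamma)\ll N^\alpha(\log N)^C\qquad(N\geq2).\]

\begin{thm}\label{T2}
Let $G\neq1$ be a connected perfect algebraic group over $k$, with simply connected cover $\pi:\widetilde G\to G$. Let $\mc{K}$ be a compact open subgroup of $\widetilde G(\mb{A}_S)$, where $\mb{A}_S$ is the ring of adeles of $k$ outside $S$. Then $\pi(\mc{K})$ has strict degree $\alpha(\g)$.
\end{thm}

Our last theorem gathers the consequences for discrete groups.

\begin{thm}\label{T3}
The following hold.
\begin{enumerate}[I.]
\item Let $G\neq1$ be a connected, simply connected, perfect algebraic group over $k$. Every finitely generated Zariski dense $S$-arithmetic subgroup of $G(k)$ with the congruence subgroup property has strict degree $\alpha(\g)$.
\item Let $\Gamma$ be an infinite finitely generated subgroup of $\GL_n(\mb{Z}[1/N_0])$. Let $G$ be its Zariski closure and $\overline\Gamma$ its closure in $\prod_{p\nmid N_0}\GL_n(\mb{Z}_p)$. If $G^\circ$ is perfect, then $\overline\Gamma$ has strict degree $\alpha(\g)$. Otherwise $R_N(\overline\Gamma)$ is infinite for some $N$.
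\item $\alpha(\g)$ is rational and depends only on $\g\otimes\mb{C}$. In each dimension it takes only finitely many values.
\end{enumerate}
\end{thm}

We do not evaluate $\alpha(\g)$ for simple Lie algebras of large rank. The integrals do, however, give exact degrees for some groups whose Levi factors have arbitrary rank.

\begin{coro}\label{C1}
If $n\geq3$ and $m\geq n^5$, then $\SL_n(\mb{Z})\ltimes\Mat_{n\times m}(\mb{Z})$ has strict degree $(nm+1)/(n^2-1)$.
\end{coro}

On the group side, the proof of Theorem \ref{T1} uses the repeated Clifford reduction of \cite{Ja,Av,AKOV2}. The new step is to carry out a parallel reduction on the Lie lattice, in the spirit of Duflo's Mackey theory \cite{Du}, and to compare the two at each stage. The sequence of reductions then never has to be parametrized. The Euler product of the integrals is treated by the methods of \cite{De,dSG,CLT}.

\section{Approximation of the local zeta functions}
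\noindent This section is devoted to Theorem \ref{T1}. After some preliminaries on the orbit method, we describe the stabilizers that occur in Clifford theory and treat finite reductive groups. The theorem then follows by an induction on unipotent radicals.

\subsection{Preliminaries}
Throughout the section $F$ is admissible, $p$ is large and $s\in[0,s_0]$. We write $A\asymp A'$ for $A\ll A'\ll A$. The implied constants and the lower bound for $p$ depend only on $G$, on $s_0$ and on the bound $c$ introduced next. We may assume that $G$ has a smooth model over $\oo$ with connected fibres and that $e_1,\ldots,e_d$ is a basis of $\g(\oo)=(\g\otimes F)\cap\Mat_n(\oo)$.

A smooth algebraic subgroup of $\GL_n$ over a perfect field has \emph{complexity at most $c$} if its ideal is generated by polynomials of degree at most $c$ in the matrix entries. By quantifier elimination for algebraically closed fields, it is a first order condition on the coefficients that given polynomials of bounded degree define such a subgroup. We use some standard facts, which pass from characteristic zero to large characteristic by spreading out and compactness. If $H$ has bounded complexity, then so do $H^\circ$ and the unipotent radical $R_u(H)$, and $H$ has boundedly many components. If $H$ is moreover connected and unipotent, then the truncated exponential series is an isomorphism of varieties $\Lie H\to H$. Recall also that $|H(\Fq)|\asymp q^{\dim H}$.

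For a subgroup $H$ of $G_{\Fq}$, let $K_H\leq G(\oo)$ be the preimage of $H(\Fq)$ and let $\kk_H\subseteq\g(\oo)$ be the preimage of $(\Lie H)(\Fq)$.

For a Lie lattice $\mf a$ over $\oo$ we put $\mf a^\vee=\Hom_\oo(\mf a,F/\oo)$. An additive character $\psi$ of $F$ with conductor $\oo$ identifies $\mf a^\vee$ with the Pontryagin dual of $\mf a$. For $\xi\in\mf a^\vee$ let
\[\rad\xi=\{X\in\mf a:\xi([X,\mf a])=0\}\qquad\text{and}\qquad w(\xi)=[\mf a:\rad\xi].\]
If $\mf a=\g(\oo)$ and $\xi(e_i)=x_i+\oo$, then $w(\xi)$ is the order of the image of $B(x):\oo^d\to(F/\oo)^d$. By the theory of elementary divisors this is $w(x)$. Hence
\begin{equation}\label{sum}
Z_F(s)=\sum_{\xi\in\g(\oo)^\vee}w(\xi)^{-1-s/2},
\end{equation}
and $Z_{F,m}(s)$ is the part of this sum in which $\xi$ vanishes on $p^m\g(\oo)$.

\begin{lemma}\label{coiso}
Let $\mf u$ be an ideal of a Lie lattice $\mf a$ and let $\nu\in\mf u^\vee$. Put $\mf l=\{Y\in\mf a:\nu([Y,\mf u])=0\}$, $\mf b=\mf u+\mf l$ and $j=[\mf a:\mf b]$. Then
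\[\sum_{\xi\in\mf a^\vee,\ \xi|_{\mf u}=\nu}w(\xi)^{-1-s/2}=j^{-1-s}\sum_{\eta\in\mf b^\vee,\ \eta|_{\mf u}=\nu}w(\eta)^{-1-s/2}.\]
\end{lemma}
\begin{proof}
Let $\xi$ extend $\nu$. We take orthogonals for the form $\xi([X,Y])$, which is non-degenerate on the finite module $\mf a/\rad\xi$. Since $\mf u^\perp=\mf l$, we have $\rad\xi\subseteq\mf b^\perp\subseteq\mf l\subseteq\mf b$. Therefore $\mf b^\perp=\rad(\xi|_{\mf b})$ and $[\mf b^\perp:\rad\xi]=j$, so that $w(\xi)=j^2w(\xi|_{\mf b})$. Each $\eta$ has exactly $j$ extensions to $\mf a$.
\end{proof}

Let $\mc N$ be the set of matrices in $\Mat_n(\oo)$ with nilpotent reduction. For $X\in\mc N$ the power $X^i$ is divisible by $p^{\lfloor i/n\rfloor}$. So, for $p$ large in terms of $n$, the series $\exp$ and $\log$ are mutually inverse isometries between $\mc N$ and $1+\mc N$, and they reduce modulo $p$ to the truncated series.

Let $U\leq G_{\Fq}$ be connected, unipotent and of bounded complexity. Then $K_U=\exp\kk_U$. This is a torsion free pro-$p$ group of dimension less than $p$, with Lie lattice $\kk_U$. The orbit method holds for such groups \cite{Go} (see also \cite{Ho}): the irreducible characters of $K_U$ correspond bijectively to the $K_U$-orbits $\Omega=K_U\nu$ in $\kk_U^\vee$, through
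\begin{equation}\label{kirillov}
\theta_\nu(\exp X)=|\Omega|^{-1/2}\sum_{\nu'\in\Omega}\psi(\nu'(X)).
\end{equation}
If $U\leq U_1$ are two such groups, it follows that $\theta_{\nu_1}$ lies over $\theta_\nu$ exactly when some element of $K_{U_1}\nu_1$ restricts to $\nu$. We also have
\begin{equation}\label{orbitsize}
\theta_\nu(1)^2=|\Omega|=w(\nu).
\end{equation}
Indeed, for $X\in\kk_U$ we have $(\ad X)^{4n}\kk_U\subseteq p^2\g(\oo)\subseteq p\kk_U$, so the series $(e^{\ad X}-1)/\ad X$ defines an automorphism of the module $\kk_U$. Thus the stabilizer of $\nu$ is $\exp(\rad\nu)$, and $\exp$ preserves measure.

Finally we recall the effect of passing to a subgroup $K'$ of finite index $e$ in a group $K$ \cite[Section 3.1]{Av}. Each irreducible representation of either group lies over or under at least one and at most $e$ irreducible representations of the other, and the dimensions differ by a factor of at most $e$. In particular, strict degree is a commensurability invariant.

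\subsection{Stabilizers}
A \emph{triple} $(H,U,\nu)$ of complexity at most $c$ consists of a connected subgroup $H\leq G_{\Fq}$, a connected unipotent normal subgroup $U$ of $H$, both of complexity at most $c$, and an element $\nu\in\kk_U^\vee$. We associate with it the Lie lattice
\[\mf l=\{Y\in\kk_H:\nu([Y,\kk_U])=0\}.\]
The point of the next lemma is that its bounds do not depend on the order of $\nu$.

\begin{lemma}\label{stab}
For every $c$ there is $c'$ such that the following hold for $p>c'$ and every triple of complexity at most $c$.
\begin{enumerate}[(a)]
\item There is a subgroup $H'$ of complexity at most $c'$, with $U\leq H'\leq H$, such that
\[K_{H'}=K_U\cdot\Stab_{K_H}(\nu)\qquad\text{and}\qquad\kk_{H'}=\kk_U+\mf l.\]
\item If $U=R_u(H)$ and $\kk_H=\kk_U+\mf l$, then $\nu$ has an extension $\xi_0\in\kk_H^\vee$ with $\xi_0([\mf l,\mf l])=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
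We first prove the same statements with $F$ replaced by $\mb E((t))$, where $\mb E$ is any field containing $k$. Here $H$ and $U$ are fixed groups over $\mb E$, and $c'$ may depend on them but not on $\nu$.

Choose $m\geq1$ such that $\nu$ kills $t^m\g(\oo)$. Let $\mathbf K_H$ and $\mathbf K_U$ be the preimages of $H$ and $U$ in the algebraic $\mb E$-group $A\mapsto G(A[t]/t^m)$. Their Lie algebras are $\kk_H/t^m\g(\oo)$ and $\kk_U/t^m\g(\oo)$, and $\mathbf K_U$ is a unipotent normal subgroup of $\mathbf K_H$. Taking residues identifies $\oo$-linear maps from these Lie algebras to $F/\oo$ with $\mb E$-linear forms. So $\nu$ has an algebraic stabilizer $\mathbf S\leq\mathbf K_H$, and $\Lie\mathbf S=\mf l/t^m\g(\oo)$ because the characteristic is zero.

The group $\mathbf K_U\mathbf S$ is the preimage of a subgroup $H'$ of $H$, and its Lie algebra is $\Lie\mathbf K_U+\Lie\mathbf S$. The unipotent group $\mathbf K_U\cap\mathbf S$ has trivial first Galois cohomology, so the $\mb E$-points of $\mathbf K_U\mathbf S$ are $\mathbf K_U(\mb E)\mathbf S(\mb E)$. This gives both equalities in (a).

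To bound the complexity of $H'$ we may assume that $\mb E$ is algebraically closed, as the construction commutes with extension of $\mb E$. Every $\nu$ has the form $X\mapsto\operatorname{tr}(AX)+\oo$ with $A\in\Mat_n(F)$. By the first equality in (a), the set $H'(\mb E)$ is defined by a fixed formula of the Denef--Pas language, with parameter $A$. Eliminate the quantifiers over the valued field by Pas' theorem \cite{Pa}, and then those over $\mb E$. We find that $H'(\mb E)$ is a Boolean combination of boundedly many hypersurfaces of bounded degree. Since it is closed, its ideal is generated in bounded degree \cite{vdDS}.

Under the hypotheses of (b), $\mathbf S$ maps onto the reductive group $H/U$ with unipotent kernel $\mathbf S\cap\mathbf K_U$. Let $\mf r'$ be the Lie algebra of a Levi subgroup of $\mathbf S$. Then $\Lie\mathbf K_H=\mf r'\oplus\Lie\mathbf K_U$, and we extend the linear form $\nu$ by zero on $\mf r'$. The extension kills $[\mf r',\mf r']$ and $[\Lie\mathbf S,\Lie\mathbf K_U]$, hence also $[\Lie\mathbf S,\Lie\mathbf S]$. The latter is an $\oo$-submodule, so the corresponding $\oo$-linear map $\xi_0$ kills it too.

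Now suppose that the lemma is false for some $c$. For every $i$ choose an admissible $F_i$, of residue characteristic greater than $i$, and a triple $(H_i,U_i,\nu_i)$ for which (a) with $c'=i$ fails or (b) fails. A non-principal ultraproduct of the $F_i$ is henselian, its value group is a $\mb Z$-group, and its residue field $\mb E$ contains $k$. By \cite{Pa} it satisfies the same sentences as $\mb E((t))$, with parameters from $k$ and from the residue field. The $H_i$ and $U_i$ define connected groups $U\lhd H$ over $\mb E$ with $U$ unipotent, and $U=R_u(H)$ if this holds for almost all $i$.

For fixed $c'$, the assertion that (a) holds for all $\nu$ is a first order sentence in the coefficients of the equations of $H$ and $U$. So is the assertion that $\xi_0$ exists whenever $\kk_H=\kk_U+\mf l$. By the first part of the proof, (a) with a fixed $c'$ and (b) hold for almost all $i$. This is a contradiction.
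\end{proof}

\subsection{Finite reductive groups}
Let $R$ be a connected reductive group over $\Fq$ of dimension at most $n^2$, and let $\mf r=(\Lie R)(\Fq)$. For a linear form $\lambda$ on $\mf r$ we define $w(\lambda)$ as before, and we put
\[Z_R(s)=\sum_{\lambda\in\mf r^*}w(\lambda)^{-1-s/2}.\]
Let $Z_R^*(s)$ be the part of this sum with $w(\lambda)>1$, and let $\zeta_R^*(s)$ be the contribution of the non-linear characters to $\zeta_{R(\Fq)}(s)$.

By a rational Levi subgroup of $R$ we mean the centralizer of an $\Fq$-torus. These form boundedly many $R(\Fq)$-conjugacy classes. Summing over the classes of proper ones, we define
\[P_R(s)=\sum_{M\neq R}q^{\dim Z(M)-s(\dim R-\dim M)/2}.\]
The simply connected cover $R^{sc}$ of $[R,R]$ is a product of Weil restrictions of absolutely almost simple groups over fields $\mb F_{q^{f_i}}$. Let $h_i^\vee$ be their dual Coxeter numbers, and put
\[\mu(R)=\min_if_i(h_i^\vee-1)\qquad\text{and}\qquad Q_R(s)=q^{\dim Z(R)-s\mu(R)}.\]
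If $R$ is a torus we put $Q_R=0$. The estimates for characters in the next lemma are of the kind found in \cite{LS} and \cite[Section 3]{AKOV2}.

\begin{lemma}\label{red}
Each of $\zeta_R^*(s)$ and $Z_R^*(s)$ is $\gg P_R(s)$ and $\ll P_R(s)+Q_R(s)$. If $R$ is semisimple and simply connected, both are $\asymp P_R(s)+Q_R(s)$. In all cases $\zeta_{R(\Fq)}(s)\asymp Z_R(s)$.
\end{lemma}
\begin{proof}
We use Lusztig's Jordan decomposition \cite[13.23 and 13.24]{DM}. The irreducible characters of $R(\Fq)$ fall into series of bounded size, indexed by the classes of semisimple elements $y$ of the dual group $R^\vee(\Fq)$. The least degree in the series of $y$ is $\asymp q^{(\dim R-\dim C(y))/2}$, where $C(y)$ is the connected centralizer.

Let $M^\vee$ be the centralizer of the torus $Z(C(y))^\circ$. It contains $C(y)$ and is dual to a rational Levi subgroup $M$ of $R$. There are boundedly many classes of groups $C(y)$, and their centres have boundedly many components. Hence $O(q^{\dim Z(M)})$ classes $y$ lead to a given $M$. On the other hand, the elements of $Z(M^\vee)^\circ(\Fq)$ on which no root outside $M^\vee$ is trivial give $\gg q^{\dim Z(M)}$ classes with $C(y)=M^\vee$. So the series with $M\neq R$ contribute $\asymp P_R(s)$, and they contain no linear characters.

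The series with $M=R$ contain $O(q^{\dim Z(R)})$ characters. A non-linear character is non-trivial on the image of $R^{sc}(\Fq)$. The least degree of a non-trivial irreducible character of $R^{sc}(\Fq)$ is $\asymp q^{\mu(R)}$, by the tables in \cite{TZ,Lu}. This proves the assertions on $\zeta_R^*$.

Since $p$ is large, an invariant form identifies $\mf r^*$ with $\mf r$, and centralizers are smooth with boundedly many components. If $\lambda$ corresponds to $X$, then $w(\lambda)=q^{\operatorname{rank}\ad X}$, and the $R(\Fq)$-orbit of $X$ has $\asymp w(\lambda)$ elements. Thus $Z_R^*(s)$ is comparable to the sum of $w(\lambda)^{-s/2}$ over the non-central orbits.

The connected centralizer of the semisimple part of $X$ is a rational Levi subgroup $M$. We have $\operatorname{rank}\ad X\geq\dim R-\dim M$, with equality if $X$ is semisimple. A given $M$ arises from $\asymp q^{\dim Z(M)}$ semisimple orbits and has boundedly many rational nilpotent orbits. So the orbits with $M\neq R$ contribute $\asymp P_R(s)$. In a simple Lie algebra the smallest non-zero nilpotent orbit has dimension $2h^\vee-2$ \cite{Wa}. It contains a rational highest root vector, as groups over finite fields are quasi-split. So the non-central orbits with $M=R$ contribute $\asymp Q_R(s)$.

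Finally, the linear characters and the forms with $w(\lambda)=1$ both number $\asymp q^{\dim Z(R)}$, which is at least $Q_R(s)$. The last assertion follows.
\end{proof}

\subsection{Comparison of characters and linear forms}
For a triple $(H,U,\nu)$ we define the finite sums
\[\zeta(H,U,\nu)=\sum_\chi\chi(1)^{-s}\qquad\text{and}\qquad Z(H,U,\nu)=\sum_\xi w(\xi)^{-1-s/2}.\]
Here $\chi$ runs over the irreducible characters of $K_H$ lying over $\theta_\nu$, and $\xi$ runs over the elements of $\kk_H^\vee$ whose restriction to $\kk_U$ lies in $K_H\nu$.

\begin{proposition}\label{compare}
For all triples of complexity at most $c$ we have $\zeta(H,U,\nu)\asymp Z(H,U,\nu)$.
\end{proposition}
\begin{proof}
We argue by induction on $\dim G-\dim U$, for all $c$ at once. Let $\Omega=K_U\nu$, let $H'$ be as in Lemma \ref{stab}, and let $H_1$ be its identity component. Then $H_1$ has bounded complexity and $\kk_{H_1}=\kk_U+\mf l$. Put
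\[j=[\kk_H:\kk_{H_1}]=q^{\dim H-\dim H_1}.\]
We have $[K_H:K_{H'}]\asymp j$ and $[K_{H'}:K_{H_1}]\asymp1$.

The group $K_{H'}$ is the stabilizer of $\Omega$ in $K_H$, so by \eqref{kirillov} it is the inertia group of $\theta_\nu$. Clifford's correspondence, followed by passage to the subgroup $K_{H_1}$ of bounded index, gives
\[\zeta(H,U,\nu)\asymp j^{-s}\zeta(H_1,U,\nu).\]
Also $|K_H\nu|=[K_H:K_{H'}]\,|\Omega|$ and $K_{H_1}\nu=\Omega$. Hence Lemma \ref{coiso} gives
\[Z(H,U,\nu)=[K_H:K_{H'}]\,j^{-1-s}Z(H_1,U,\nu)\asymp j^{-s}Z(H_1,U,\nu).\]
It remains to treat the triple $(H_1,U,\nu)$, which has the same lattice $\mf l$. Let $U_1=R_u(H_1)$.

Suppose that $U_1\neq U$. Let $\nu_1$ run over representatives of the $K_{H_1}$-orbits of those elements of $\kk_{U_1}^\vee$ whose restriction to $\kk_U$ lies in $\Omega$. By Clifford's theorem and \eqref{kirillov} on one side, and by definition on the other,
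\[\zeta(H_1,U,\nu)=\sum_{\nu_1}\zeta(H_1,U_1,\nu_1)\qquad\text{and}\qquad Z(H_1,U,\nu)=\sum_{\nu_1}Z(H_1,U_1,\nu_1).\]
The new triples have bounded complexity, so the inductive hypothesis applies term by term.

Suppose now that $U_1=U$. Then $R=H_1/U$ is reductive, $K_{H_1}/K_U=R(\Fq)$ by Lang's theorem, and $\kk_{H_1}/\kk_U=\mf r$. The obstruction to extending the invariant character $\theta_\nu$ to $K_{H_1}$ lies in $H^2(R(\Fq),\mb C^\times)$. It has $p$-power order because $K_U$ is a pro-$p$ group \cite[Section 3.5]{Av}. The kernel and cokernel of $R^{sc}(\Fq)\to R(\Fq)$ have order prime to $p$, and $R^{sc}(\Fq)$ has trivial Schur multiplier for large $p$ \cite{St}. So the obstruction vanishes, and Gallagher's theorem \cite[Corollary 6.17]{Is} yields
\[\zeta(H_1,U,\nu)=|\Omega|^{-s/2}\zeta_{R(\Fq)}(s).\]

Take $\xi_0\in\kk_{H_1}^\vee$ as in Lemma \ref{stab}(b). The extensions of $\nu$ are the $\xi=\xi_0+\lambda$ with $\lambda\in\mf r^*$. As $\kk_{H_1}=\kk_U+\mf l$, an element $X$ lies in $\rad\xi$ if and only if $X\in\mf l$ and $\xi([X,\mf l])=0$. By the choice of $\xi_0$, this means that $X\in\mf l$ and that its image in $\mf r$ lies in $\rad\lambda$. The map $\mf l\to\mf r$ is onto, and $[\kk_{H_1}:\mf l]=[\kk_U:\rad\nu]=|\Omega|$ by \eqref{orbitsize}. Thus $w(\xi)=|\Omega|\,w(\lambda)$, and
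\[Z(H_1,U,\nu)=|\Omega|\sum_\lambda\big(|\Omega|\,w(\lambda)\big)^{-1-s/2}=|\Omega|^{-s/2}Z_R(s).\]
Lemma \ref{red} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $G$ also for $G_{\Fq}$, and let $U=R_u(G)$ and $L=G/U$. With $\nu$ running over representatives of the $G(\oo)$-orbits in $\kk_U^\vee$, we have
\begin{equation}\label{split}
\zeta_{G(\oo)}(s)=\zeta_{L(\Fq)}(s)+\sum_{\nu\neq0}\zeta(G,U,\nu),\qquad
Z_F(s)=Z_L(s)+\sum_{\nu\neq0}Z(G,U,\nu).
\end{equation}
Keeping only the $\nu$ that vanish on $p^m\g(\oo)$, we obtain $\zeta_{G(\oo/p^m\oo)}(s)$ and $Z_{F,m}(s)$. The first assertion now follows from Proposition \ref{compare} and Lemma \ref{red}. If $G$ is perfect and simply connected, then $L$ is semisimple and simply connected. In this case
\[\zeta_{L(\Fq)}(s)-1=\zeta_L^*(s)\asymp Z_L^*(s)=Z_L(s)-1,\]
which gives the second assertion.
\end{proof}

\section{The degree of representation growth}
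\noindent From now on $\g$ is a non-zero perfect Lie algebra over $k$. We begin by evaluating the integrals $Z_F$ on a resolution of singularities. Theorem \ref{T2} is deduced from this and from the results of Section 1. We then pass to discrete groups, and we end with the computation in Corollary \ref{C1}.

\subsection{The Euler product of the integrals}
Consider the ideal sheaf on $\mb P^d$ generated by the forms $x_0^{d-r}f$, where $f$ is an $r\times r$ minor of $B$ and $0\leq r\leq d$. It is trivial on $\mb A^d$. Choose a log resolution $Y\to\mb P^d$ over $k$ of this ideal and of the hyperplane $x_0=0$, which is an isomorphism over $\mb A^d$. The boundary $Y\setminus\mb A^d$ is a divisor with normal crossings whose $k$-irreducible components $E_i$, $i\in T$, are smooth. Put $a_i=a(E_i)$ and $b_i=b(E_i)$.

The minors of $B$ generate $\mc O_Y(\sum a_iE_i)$, and the divisor of $dx_1\wedge\dots\wedge dx_d$ is $-\sum b_iE_i$. Since $\g$ is perfect, the entries of $B$ span all linear forms. Some $x_l$ has a pole along $E_i$, so $a_i\geq1$ for every $i$.

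\begin{lemma}\label{kappa}
We have $\kappa(\g)=\max_{i\in T}b_i/a_i$. This number does not depend on the basis of $\g$ and does not change under extension of the ground field. For given $d$ it takes finitely many values.
\end{lemma}
\begin{proof}
Let $E$ be a divisor over $Y$ and let $m_i$ be the order along $E$ of a local equation of $E_i$. Then $a(E)=\sum m_ia_i$. A volume form with logarithmic poles along the boundary of $Y$ has at most a simple pole along $E$, so $b(E)\leq1+\sum m_i(b_i-1)$. If $a(E)>0$, then $\sum m_i\geq1$ and hence $b(E)\leq\sum m_ib_i$. This proves the formula.

A change of basis does not alter the span of the minors, and a log resolution remains one after a field extension. Finally, the perfect Lie brackets on a $d$-dimensional space form a scheme of finite type over $\mb Q$. A log resolution at the generic point of an irreducible closed subset spreads out to a dense open part of that subset, with constant numerical data. Noetherian induction gives the last assertion.
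\end{proof}

For a finite place $v$ of $k$ we write $q_v$ for the size of the residue field, $\oo_v$ for the valuation ring of $k_v$, and $Z_v$ for $Z_{k_v}$. We abbreviate $\alpha(\g)$ to $\alpha$.

\begin{proposition}\label{euler}
We have $Z_v(\alpha)<\infty$ for every finite place $v$. There are $a>0$, $\delta>0$ and a set $\mc P$ of places of positive natural density such that
\begin{equation}\label{local}
Z_v(s)-1\ll q_v^{-1-a(s-\alpha)}
\end{equation}
for almost all $v$ and all $s\in[\alpha,\alpha+2\delta]$, and such that the reverse estimate holds for $v\in\mc P$. In particular the product of the $Z_v(s)$ over any cofinite set of finite places has abscissa of convergence $\alpha$.
\end{proposition}
\begin{proof}
Put $u_i(s)=a_i(1+s/2)-b_i+1$. By Lemma \ref{kappa}, $\min_iu_i(\alpha)=1$. Near any point of the compact manifold $Y(k_v)$ there are coordinates in which the measure $w(x)^{-1-s/2}dx$ is a constant multiple of $\prod|y_i|^{u_i(s)-1}dy$, the product being over the $E_i$ through the point. So $Z_v(s)$ is finite when all $u_i(s)$ are positive.

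For $I\subseteq T$ let $E_I^\circ$ be the set of points that lie on $E_i$ exactly for $i\in I$. At a place of good reduction, with $q=q_v$, summing over residue classes gives Denef's formula \cite{De,CLT}:
\[Z_v(s)=q^{-d}\sum_{I\subseteq T}|E_I^\circ(\Fq)|\prod_{i\in I}\frac{q-1}{q^{u_i(s)}-1}.\]
The term $I=\emptyset$ equals $1$. Since $|E_I^\circ(\Fq)|\ll q^{d-|I|}$, for $s\geq\alpha$ the term of $I$ is $\ll q^{-\sum_{i\in I}u_i(s)}$.

Choose a finite Galois extension of $k$ over which all geometric components of the $E_i$ are defined. Let $\mc P$ consist of the sufficiently large places that split completely in it. For $v\in\mc P$ the Lang--Weil estimate shows that the term of $\{i\}$ is $\gg q^{-u_i(s)}$.

Let $a$ be the least value of $a_i/2$ among the $i$ with $u_i(\alpha)=1$. If $\delta$ is small, then $\min_iu_i(s)=1+a(s-\alpha)$ on $[\alpha,\alpha+2\delta]$. Both estimates follow. They show that the Euler product converges for $s>\alpha$ and diverges at $s=\alpha$.
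\end{proof}

\begin{lemma}\label{coxeter}
Let $\mf s$ be a simple quotient of $\g\otimes\overline k$, with Coxeter number $h$ and dual Coxeter number $h^\vee$. Then $\alpha>2/h\geq1/(h^\vee-1)$.
\end{lemma}
\begin{proof}
After enlarging $k$ we may assume that the quotient is defined over $k$. For almost all $v$ the sum \eqref{sum} for $\mf s$ is then part of the sum for $\g$. So $\alpha\geq\alpha(\mf s)$ by Proposition \ref{euler}. If $\mf s$ has rank $r$, then its dimension is $rh+r$ and its commutator matrix has generic rank $rh$. The hyperplane at infinity gives $\kappa(\mf s)\geq(rh+r+1)/(rh)$, so $\alpha(\mf s)>2/h$. The inequality $h^\vee-1\geq h/2$ is read off from the list of root systems.
\end{proof}

\subsection{Adelic groups}
\begin{proof}[Proof of Theorem \ref{T2}]
Fix an embedding of $\widetilde G$ in a general linear group. Up to commensurability, $\pi(\mc K)$ is the group $\Delta=\prod_{v\notin S}\Delta_v$ with $\Delta_v=\pi(\widetilde G(\oo_v))$. Put $f_v(s)=\zeta_{\Delta_v}(s)-1$.

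We first show that $f_v(\alpha)<\infty$ for every $v$. For large $e$, the lattice $\mf a=p^e\sum_i\oo_ve_i$ is the Lie lattice of a uniform open subgroup of $\Delta_v$. The zeta function of this subgroup is $\sum_{\xi\in\mf a^\vee}w(\xi)^{-1-s/2}$, by \cite[Corollary 2.13]{Ja} (see also \cite[Section 3]{AKOV1}). The commutator matrix of $\mf a$ is $B(p^ex)$, so this sum is a constant multiple of $Z_v(s)$. It is finite at $\alpha$ by Proposition \ref{euler}.

Next we show that, after decreasing $\delta$, for almost all $v$ and all $s\in[\alpha,\alpha+2\delta]$,
\begin{equation}\label{fv}
f_v(s)\ll q_v^{-1-a(s-\alpha)},\qquad\text{and}\qquad f_v(s)\asymp q_v^{-1-a(s-\alpha)}\quad\text{if }v\in\mc P.
\end{equation}
The upper bound follows from Theorem \ref{T1} for $\widetilde G$ and from \eqref{local}. For the lower bound we use the notation of \eqref{split}. For almost all $v$, the group $\Delta_v$ contains $K_U$ and is normal in $G(\oo_v)$, with abelian quotient of bounded order. So the non-linear characters of $L(\mb F_{q_v})$, and the characters lying over some $\theta_\nu$ with $\nu\neq0$, lie over non-trivial characters of $\Delta_v$. By Proposition \ref{compare} and Lemma \ref{red},
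\[f_v(s)\gg\zeta_L^*(s)+\sum_{\nu\neq0}\zeta(G,U,\nu)\gg P_L(s)+\sum_{\nu\neq0}Z(G,U,\nu).\]
Using Lemma \ref{red} once more we obtain
\[Z_v(s)-1\ll f_v(s)+q_v^{-s\mu(L)}.\]
The integer $\mu(L)$ takes finitely many values, and $\alpha\mu(L)>1$ by Lemma \ref{coxeter}. For small $\delta$ the last term is therefore $o(q_v^{-1-2a\delta})$. This proves \eqref{fv}.

For $0<\varepsilon\leq2\delta$ it follows that
\[\zeta_\Delta(\alpha+\varepsilon)\ll\exp\Big(O\Big(\sum_vq_v^{-1-a\varepsilon}\Big)\Big)\ll\varepsilon^{-C}\]
for some $C$. Since $R_N(\Delta)\leq N^{\alpha+\varepsilon}\zeta_\Delta(\alpha+\varepsilon)$, the choice $\varepsilon=1/\log N$ gives the upper bound for $R_N(\Delta)$.

For the lower bound, let $v\in\mc P$ be large, let $q=q_v$ and let $D>1$. The characters of $\Delta_v$ of degree greater than $Dq^a$ contribute at most $(Dq^a)^{-\delta}f_v(\alpha)$ to $f_v(\alpha+\delta)$. The non-trivial ones of degree less than $q^a/D$ contribute at most $(q^a/D)^\delta f_v(\alpha+2\delta)$. By \eqref{fv}, both quantities are $\ll D^{-\delta}f_v(\alpha+\delta)$. We can thus fix $D$, independently of $v$, so that the characters with degree in $[q^a/D,Dq^a]$ contribute $\gg q^{-1-a\delta}$. Their number is then $\gg q^{a\alpha-1}$. Non-trivial characters of different factors are different characters of $\Delta$, so
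\[R_N(\Delta)\gg\sum_{v\in\mc P,\ Dq_v^a\leq N}q_v^{a\alpha-1}\gg\frac{N^\alpha}{\log N}\]
for large $N$.
\end{proof}

\subsection{Discrete groups}
\begin{proof}[Proof of Theorem \ref{T3}]
I. Let $\Gamma$ be the given subgroup. Write $G=U\ltimes L$ with $U$ unipotent and $L$ semisimple and simply connected. Since $\Gamma$ is Zariski dense, no $k$-simple factor of $L$ is compact at all places of $S$. By strong approximation \cite[Theorem 7.12]{PR}, the closure of $\Gamma$ in $G(\mb A_S)$ is compact and open. As the congruence kernel is finite, $\widehat\Gamma$ is commensurable with this closure. So $\widehat\Gamma$ has strict degree $\alpha$ by Theorem \ref{T2}. In particular every finite index subgroup of $\Gamma$, being finitely generated, has finite abelianization.

We still have to count the representations with infinite image. Passing to a finite index subgroup, we may assume that $\Gamma=\Gamma_U\rtimes\Gamma_L$ with $\Gamma_U\leq U(k)$ and $\Gamma_L\leq L(k)$. The retract $\Gamma_L$ inherits the congruence subgroup property. Put $L_\infty=L(k\otimes_{\mb Q}\mb C)$. By \cite[Theorem 3.3]{LL} (see also \cite[Section 2]{AKOV2}), after shrinking $\Gamma_L$ we may assume that its proalgebraic completion is $L_\infty\times\widehat\Gamma_L$.

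Let $\rho$ be an irreducible representation of $\Gamma$. The identity component of the Zariski closure of $\rho(\Gamma)$ is reductive, and it is semisimple by the finiteness of abelianizations. Hence the nilpotent normal subgroup $\rho(\Gamma_U)$ is finite. On $\Gamma_L$ we have $\rho=\sigma\tau$, where $\sigma$ is a rational representation of $L_\infty$ and $\tau$ is a representation with finite image that commutes with $\sigma$. The connected group $\sigma(L_\infty)$ lies in the Zariski closure of $\rho(\Gamma_L)$. It therefore normalizes, and so centralizes, the finite group $\rho(\Gamma_U)$. Thus $u\gamma\mapsto\rho(u)\tau(\gamma)$ is a representation of $\Gamma$ with finite image that commutes with $\sigma$.

It follows that $\rho$ is the tensor product of an irreducible rational representation of $L_\infty$ and an irreducible representation of $\widehat\Gamma$. Consequently
\[R_N(\widehat\Gamma)\leq R_N(\Gamma)\leq\sum_\sigma R_{N/\dim\sigma}(\widehat\Gamma)\ll N^\alpha(\log N)^C\sum_\sigma(\dim\sigma)^{-\alpha},\]
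where $\sigma$ runs over the irreducible rational representations of $L_\infty$. By \cite[Theorem 5.1]{LL}, the abscissa of convergence of $\sum_\sigma(\dim\sigma)^{-s}$ is the largest value of $2/h$ among the simple factors. This is less than $\alpha$ by Lemma \ref{coxeter}, so the last sum is finite.

II. Suppose that $G^\circ$ is perfect, and let $\pi:\widetilde G\to G^\circ$ be its simply connected cover. The group $G^\circ(\mb Q)/\pi(\widetilde G(\mb Q))$ is abelian of finite exponent. So the preimage $\Lambda$ of $\Gamma$ in $\widetilde G(\mb Q)$ maps onto a finite index subgroup of $\Gamma$. The group $\Lambda$ is finitely generated, Zariski dense, and bounded at every $p\nmid N_0$. By Nori's strong approximation theorem \cite[Theorem 5.4]{No}, such a subgroup of a connected simply connected group has open closure $\mc K$ in $\widetilde G(\mb A_S)$, where $S$ consists of $\infty$ and the primes dividing $N_0$. Then $\pi(\mc K)$ has finite index in $\overline\Gamma$, and Theorem \ref{T2} applies.

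If $G^\circ$ is not perfect, then $\Gamma\cap G^\circ$ has infinite image in $G^\circ/[G^\circ,G^\circ]$. Projecting to one prime, we see that an open subgroup of $\overline\Gamma$ has infinitely many linear characters. Hence $R_N(\overline\Gamma)$ is infinite for some $N$.

III. This is contained in Lemma \ref{kappa}.
\end{proof}

\subsection{A family of examples}
\begin{proof}[Proof of Corollary \ref{C1}]
The group inherits the congruence subgroup property from $\SL_n(\mb Z)$. Put $d_0=n^2-1$ and $\alpha_0=(nm+1)/d_0$. By Theorem \ref{T3} and Proposition \ref{euler}, it suffices to show that, for $\g=\mf{sl}_n\ltimes\Mat_{n\times m}$, the product of the $Z_p(s)$ over large $p$ has abscissa of convergence $\alpha_0$. Let $s\geq\alpha_0$, so that $s\geq d_0$. For a Lie lattice $\mf a$ write $Z_{\mf a}(s)=\sum_{\xi\in\mf a^\vee}w(\xi)^{-1-s/2}$.

Let $\mf u=\Mat_{n\times m}(\mb Z_p)$. An element $\nu\in\mf u^\vee$ amounts to a homomorphism $\mb Z_p^n\to(\mb Q_p/\mb Z_p)^m$. Write its kernel as $p^b\Lambda$, where $\Lambda$ has index $p^c$ in $\mb Z_p^n$ and is not contained in $p\mb Z_p^n$. There are at most $p^{nc}$ lattices of index $p^c$, so at most $p^{nc+m(nb+c)}$ elements $\nu$ have given invariants $b$ and $c$.

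The stabilizer of $\nu$ in $\mf{sl}_n(\mb Z_p)$ is $p^b\mf a$, where $\mf a$ consists of the matrices of trace zero with image in $\Lambda$. The index of $\mf a$ in $\mf{sl}_n(\mb Z_p)$ is $p^{nc}$. The abelian ideal $\mf u$ lies in the radical of every extension of $\nu$ to $\mf u+p^b\mf a$, and $Z_{p^b\mf a}=p^{bd_0}Z_{\mf a}$. By Lemma \ref{coiso}, the extensions of $\nu$ therefore contribute
\begin{equation}\label{contribution}
p^{-bd_0s-nc(1+s)}Z_{\mf a}(s)
\end{equation}
to $Z_p(s)$.

An element of $\mf{sl}_n(\mb Z_p)^\vee$ of order $p^e$ has $w\geq p^{2e}$, so $Z_{\mf{sl}_n(\mb Z_p)}(d_0)\leq(1-p^{-2})^{-1}$. Each $\eta\in\mf a^\vee$ has $p^{nc}$ extensions $\xi$ to $\mf{sl}_n(\mb Z_p)$, and these satisfy $w(\xi)\leq p^{2nc}w(\eta)$. Hence
\[Z_{\mf a}(s)\leq Z_{\mf a}(d_0)\leq p^{n^3c}(1-p^{-2})^{-1}.\]
Summing \eqref{contribution} over $\nu$ we get
\[Z_p(s)\leq(1-p^{-2})^{-1}\sum_{b,c\geq0}p^{\,b(nm-d_0s)+c(m-ns+n^3)}.\]
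Since $m\geq n^5$, we have $m-ns+n^3\leq n^3-m/d_0\leq-2$. So the Euler product converges for $s>\alpha_0$.

On the other hand, at least $p^{nm}/2$ elements $\nu$ have $b=1$ and $c=0$. By \eqref{contribution} they give $Z_p(\alpha_0)\geq1+1/(2p)$. So the Euler product diverges at $\alpha_0$.
\end{proof}

\end{document}
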